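\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}

\title[Loewy series of Specht modules]{On the Loewy series of Specht modules and Martin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{ex}{Example}

\newcommand{\h}{\mathcal{H}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Alg}{\mathfrak{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\im}{im}
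\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\PB}{PBr}

\begin{document}
\begin{abstract}
Let $\h$ be a Hecke algebra of type $A$ over a field of characteristic zero, at a root of unity of order $e\geq 3$. We determine the Ext-quiver of $\h$, the radical series of the Specht modules labelled by $e$-restricted partitions, and the radical and socle series of all the projective modules. In particular, every indecomposable projective module in a block of weight $w$ is rigid of Loewy length $2w+1$, so that Martin's conjecture holds for $\h$. We also prove that Martin's original conjecture, which concerns blocks of symmetric groups with abelian defect groups, is false.
\end{abstract}
\maketitle

\section{Introduction}

A central aim in the representation theory of the Hecke algebras $\h=\h_{F,q}(\sym_n)$ is to understand how the Specht modules $S^\la$ are built from simple modules. One source of information is the homomorphisms between them. Lyle~\cite{Lyle} developed methods for computing these, and Fayers and Lyle~\cite{FL} used such homomorphisms to prove that many Specht modules are reducible. In this paper we ask for the Loewy layers of the Specht modules and of the projective modules.

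Suppose that $F$ has characteristic zero. By Ariki's theorem~\cite{Ariki}, the composition multiplicities of $S^\la$ are the values at $v=1$ of the polynomials $d_{\la\mu}(v)$ of Lascoux, Leclerc and Thibon~\cite{LLT}. For the $q$-Schur algebra more is known: the coefficients of these polynomials describe the Jantzen filtrations of the Weyl modules~\cite{Shan} and, because the algebra is Koszul~\cite{SVV}, their radical series. This does not settle the question for $\h$. The Schur functor kills some simple modules, so it may create new extensions and shorten Loewy series; when $q=-1$ it does both. Extensions on the two sides of the Schur functor have been compared by Kleshchev and Sheth~\cite{KS}, Kleshchev and Nakano~\cite{KN} and Doty, Erdmann and Nakano~\cite{DEN}, and the parallel problem for Khovanov arc algebras is treated in~\cite{arc}. We prove that if $q\neq -1$ then the Schur functor creates no new extensions between simple modules. From this we obtain the Ext-quiver of $\h$, the radical series of $S^\la$ for $e$-restricted $\la$, the socle series of $S^\la$ for $e$-regular $\la$, and both series for the projective modules.

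The last of these is the subject of a conjecture of Martin (see~\cite{Tan}): in a block of a symmetric group of weight $w$, in odd characteristic $p>w$, every indecomposable projective module should have Loewy length $2w+1$. This was proved for $w=2$ by Scopes~\cite{Scopes}, for $w=3$ by Tan~\cite{Tan} and for Rouquier blocks by Chuang and Tan~\cite{CT}. Our results show that it holds in every weight for Hecke algebras in characteristic zero with $q\neq-1$. For the symmetric groups themselves we show that it is false, and that it remains false if $p$ is required to exceed any given polynomial in $w$. The counterexamples are the blocks in which Williamson~\cite{Williamson} disproved James's conjecture.

Section~\ref{Main} fixes notation, states the results and gives examples and applications. The two results on which everything else depends, Theorem~\ref{ExtThm} and Theorem~\ref{SymThm}, are proved in Section~\ref{Proofs}. The first proof regards simple $\h$-modules as local systems on configuration spaces, and the second uses parity sheaves. In Section~\ref{DJ} we restate our description of the Specht modules in the conventions of Dipper and James.

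\section{Main results}\label{Main}

\subsection{Hecke algebras and $q$-Schur algebras}

We follow the conventions of~\cite{Lyle} and~\cite{Mathas}, except that we use the anti-automorphism fixing the generators to turn right modules into left modules. All modules are finite-dimensional. A module is \emph{rigid} if its radical series and its socle series coincide.

Let $q\in\C$ be a primitive $e^{\text{th}}$ root of unity, where $e\geq 3$. The Hecke algebra $\h=\h_n$ is the quotient of the complex group algebra of the braid group $\Br_n=\langle T_1,\ldots,T_{n-1}\rangle$ by the relations $(T_i-q)(T_i+1)=0$. It is defined and split over $\mathbb{Q}(q)$, so the results below hold equally over any field of characteristic zero. It is self-injective, with basis $\{T_x\mid x\in\sym_n\}$. For a composition $\alpha$ of $n$, put
\[m_\alpha=\sum_{x\in\sym_\alpha}T_x.\]

For $\la\vdash n$, let $S^\la$ be the Specht module, that is, the cell module for the Murphy basis. The partition $\la$ is \emph{$e$-restricted} if $\la_i-\la_{i+1}<e$ for all $i$, and is \emph{$e$-regular} if its conjugate $\la'$ is $e$-restricted. If $\la$ is $e$-restricted then $S^\la$ has a simple head $D^\la$, whose projective cover we denote by $P^\la$. Each simple $\h$-module arises exactly once in this way. The \emph{weight} of $\la$, or of its block, is the number of rim $e$-hooks which must be removed from $\la$ to reach its $e$-core. If $\#$ is the automorphism $T_i\mapsto q-1-T_i$ and $\diamond$ denotes duality then~\cite[Theorem~5.2]{Murphy}
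\begin{equation}\label{dual}
(S^\la)^\diamond\cong (S^{\la'})^\#.
\end{equation}
In particular, $S^\la$ has a simple socle if $\la$ is $e$-regular.

The $q$-Schur algebra is $\Sch=\End_\h(\bigoplus_\alpha m_\alpha\h)$, where $\alpha$ runs over the compositions of $n$ with $n$ non-negative parts. The projections onto the summands decompose each $\Sch$-module $M$ into weight spaces $M_\alpha$. Taking the weight space for $\omega=(1^n)$ gives an exact functor from $\S\!$-modules to $\h$-modules, the \emph{Schur functor}. It sends the Weyl module $\Delta(\la)$ to $S^\la$. It sends the simple head $L(\la)$ of $\Delta(\la)$ to $D^\la$ if $\la$ is $e$-restricted, and to zero otherwise.

Let $d_{\la\mu}(v)\in\mathbb{N}[v]$ be the coefficient of $\la'$ in the canonical basis vector $G(\mu')$ of the Fock space~\cite{LLT,LT}. We have $d_{\mu\mu}(v)=1$, and $v$ divides $d_{\la\mu}(v)$ if $\la\neq\mu$. Put
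\[c_{\la\mu}(v)=\sum_{\nu\vdash n}d_{\nu\la}(v)d_{\nu\mu}(v).\]
If $\mu$ is $e$-restricted, of weight $w$, then $d_{\la\mu}(v)$ is computed by the LLT algorithm and, by~\cite[\S7]{LLT},
\begin{equation}\label{Mull}
d_{\la\mu}(v)=v^w d_{\la'\mu^\ast}(v^{-1}),
\end{equation}
where $\mu\mapsto\mu^\ast$ is the Mullineux involution on $e$-restricted partitions.

The next result is a consequence of the Koszulity of $\Sch$, proved by Shan, Varagnolo and Vasserot~\cite{SVV}. For the identification of the graded multiplicities see also~\cite{Maksimau,Webster}.

\begin{theorem}[\cite{SVV,Maksimau,Webster}]\label{Koszul}
The basic algebra $A$ of $\Sch$ has a grading $A=\bigoplus_{j\geq0}A_j$ such that $A_0$ is spanned by orthogonal primitive idempotents $1_\la$, for $\la\vdash n$, and $A$ is generated by $A_0$ and $A_1$. Regarded as an $A$-module, $\Delta(\la)$ is a graded quotient of $A1_\la$, and
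\[\sum_{j}\dim(1_\mu\Delta(\la)_j)\,v^j=d_{\la\mu}(v),\qquad \sum_j\dim(1_\mu A_j1_\la)\,v^j=c_{\la\mu}(v).\]
\end{theorem}

Let $f$ be the sum of the idempotents $1_\la$ with $\la$ $e$-restricted. Then $fAf$ is the basic algebra of $\h$, and the Schur functor becomes $M\mapsto fM$.

\subsection{Loewy series in characteristic zero}

\begin{theorem}\label{ExtThm}
Suppose that $\la$ and $\mu$ are $e$-restricted partitions of $n$. Then the Schur functor induces an isomorphism
\[\Ext^1_{\Sch}(L(\la),L(\mu))\cong\Ext^1_\h(D^\la,D^\mu).\]
\end{theorem}

The proof is given in Section~\ref{ExtProof}. Here we draw the consequences.

\begin{corollary}\label{DegreeOne}
The algebra $fAf$ is generated by its elements of degrees $0$ and $1$.
\end{corollary}

\begin{proof}
Let $J=fA_{\geq1}f$ be the radical of $fAf$. By Theorem~\ref{ExtThm}, every $fAf$-module of length at most two has the form $fM$ for an $A$-module $M$ of length at most two. It is therefore killed by $fA_{\geq2}f=f(\rad A)^2f$. Since $fAf/J^2$ embeds in a direct sum of modules of length at most two, $fA_{\geq 2}f\subseteq J^2$. So each homogeneous element of degree $j\geq2$ is a sum of products of elements of degree less than $j$.
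\end{proof}

Over an algebra of this kind, the grading filtration of a graded module with simple head is its radical series, and the grading filtration of a graded module with simple socle is its socle series~\cite[Proposition~2.4.1]{BGS}. This gives our main result in characteristic zero.

\begin{theorem}\label{Loewy}
Let $\la$ and $\mu$ be partitions of $n$ in a block of weight $w$, and suppose that $\mu$ is $e$-restricted.
\begin{enumerate}
\item If $\la$ is $e$-restricted then
\[\sum_{j\geq0}[\rad^jS^\la/\rad^{j+1}S^\la:D^\mu]\,v^j=d_{\la\mu}(v).\]
\item If $\la$ is $e$-regular then
\[\sum_{j\geq0}[\soc^{j+1}S^\la/\soc^{j}S^\la:D^\mu]\,v^{w-j}=d_{\la\mu}(v).\]
If $\la$ is also $e$-restricted then $S^\la$ is rigid, of Loewy length $w+1$.
\item If $\la$ is $e$-restricted then $P^\la$ is rigid, of Loewy length $2w+1$, and
\[\sum_{j\geq0}[\rad^jP^\la/\rad^{j+1}P^\la:D^\mu]\,v^j=c_{\la\mu}(v).\]
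\item If $\la$ is $e$-restricted then $\dim\Ext^1_\h(D^\la,D^\mu)$ is the coefficient of $v$ in $d_{\la\mu}(v)+d_{\mu\la}(v)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The modules $S^\la$ and $P^\la$ correspond to the graded $fAf$-modules $f\Delta(\la)$ and $fA1_\la$, whose graded multiplicities are given by Theorem~\ref{Koszul}. If $\la$ is $e$-restricted then both have a simple head in degree $0$. By Corollary~\ref{DegreeOne}, this proves (1) and the formula in (3). Taking the coefficient of $v$ in that formula gives (4).

By Equation~\ref{Mull}, $d_{\nu\mu}(v)$ has degree at most $w$, with equality if $\nu'=\mu^\ast$. Hence the top degree of $fA1_\la$ is $2w$ if $\la$ is $e$-restricted, and the top degree of $f\Delta(\la)$ is $w$ if $\la$ is $e$-regular. In both cases the socle is simple, and the remaining statements follow.
\end{proof}

\begin{ex}
Let $e=3$ and $\la=(3,2,1)$, so that $w=2$. The non-zero polynomials $d_{\la\mu}(v)$ are $1$ for $\mu=\la$, then $v$ for $\mu=(3,1^3),(2^3),(1^6)$, and $v^2$ for $\mu=(2,1^4)$. So $S^\la$ is rigid, with layers
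\[\begin{array}{c}D^{(3,2,1)}\\ D^{(3,1^3)}\oplus D^{(2^3)}\oplus D^{(1^6)}\\ D^{(2,1^4)}\end{array}\]
of dimensions $4$, $8$ and $4$.
\end{ex}

\begin{ex}
The assumption $e\geq3$ is needed. If $q=-1$ then $\h_2\cong\C[t]/(t^2)$ is a block of weight $1$ and Loewy length $2$, and the conclusion of Theorem~\ref{ExtThm} fails.
\end{ex}

\begin{remark}
The polynomial $d_{\la\mu}(v)$ is even or odd according as $\la$ and $\mu$ have equal or opposite relative $e$-signs~\cite{TanParity}. So Theorem~\ref{Loewy}(4) shows that the Ext-quiver of $\h$ is bipartite, as Fayers and Tan~\cite{FT} found for symmetric group blocks of weight three. Note that we do not determine the radical series of $S^\la$ when $\la$ is not $e$-restricted, in which case the head need not be simple.
\end{remark}

Homomorphisms between Specht modules are compatible with these layers in a strong sense.

\begin{corollary}
Suppose that $\la$ and $\mu$ are $e$-restricted. Then $\Hom_\h(S^\mu,S^\la)$ has a basis such that for each basis element $\Theta$ there is an integer $j$, with $v^j$ occurring in $d_{\la\mu}(v)$, for which
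\[\Theta(\rad^iS^\mu)=\Theta(S^\mu)\cap\rad^{i+j}S^\la\qquad\text{for all }i\geq0.\]
\end{corollary}

\begin{proof}
Choose a basis of homogeneous maps $f\Delta(\mu)\to f\Delta(\la)$, and let $j$ be the degree of $\Theta$.
\end{proof}

Our last application is to the branching rule. Let $\mathsf{e}_i$ be the $i$-restriction functor and, for a simple module $D$, let $\varepsilon_i(D)=\max\{k\mid \mathsf{e}_i^kD\neq0\}$.

\begin{corollary}
If $D$ is a simple $\h$-module and $\mathsf{e}_iD\neq0$ then $\mathsf{e}_iD$ is rigid, of Loewy length $2\varepsilon_i(D)-1$.
\end{corollary}

\begin{proof}
Give the basic algebra $R$ of $\h_{n-1}$ the Khovanov--Lauda--Rouquier grading, normalized so that the self-dual simple modules lie in degree $0$. By the theorem of Brundan and Kleshchev~\cite{BK}, its graded Cartan numbers are the polynomials $c_{\la\mu}(v)$. Hence $\rad R=R_{\geq1}$ and $\rad^jR\subseteq R_{\geq j}$. By Theorem~\ref{Loewy}(3) the last two spaces have the same dimension, so $R$ is generated in degrees $0$ and $1$. Now $\mathsf{e}_iD$ is a graded module with a simple head in degree $1-\varepsilon_i(D)$ and a simple socle in degree $\varepsilon_i(D)-1$~\cite[\S4]{BK}, and the result follows.
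\end{proof}

\subsection{The symmetric groups}

The analogue of Theorem~\ref{Loewy}(3) can fail for a symmetric group even when the weight is much smaller than the characteristic. Recall that the $p$-canonical basis for $\sym_N$ consists of the characters of the indecomposable parity sheaves on the flag variety of $\mathrm{GL}_N(\C)$, with coefficients in characteristic $p$.

\begin{theorem}\label{SymThm}
Let $F$ be a field of characteristic $p>N$ and let $w=\binom N2$. Suppose that the $p$-canonical basis for $\sym_N$ is different from the Kazhdan--Lusztig basis. Then the principal block of $F\sym_{pw}$, which has weight $w$, has an indecomposable projective module of Loewy length at least $2w+3$.
\end{theorem}

This is proved in Section~\ref{SymProof}. By Williamson's theorem~\cite{Williamson}, together with its appendix by Kontorovich, McNamara and Williamson, there is a constant $c>1$ such that for all large $N$ the two bases differ for some prime $p>c^N$. Since $w$ is quadratic in $N$, we obtain the following.

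\begin{corollary}
Martin's conjecture is false. Indeed, for any polynomial $g$ there are infinitely many pairs $(p,w)$ with $p>g(w)$ for which the principal block of $\mathbb{F}_p\sym_{pw}$ has Loewy length at least $2w+3$.
\end{corollary}

\section{Proofs}\label{Proofs}

\subsection{Proof of Theorem~\ref{ExtThm}}\label{ExtProof}

We shall see that an extension of simple $\h$-modules lifts to $\Sch$ provided that it stays exact after multiplication by the elements $m_{(e^k,1^{n-ke})}$. To establish this exactness we restrict, one factor at a time, to copies of $\h_e$.

The algebra $\h_e$ has a unique non-simple block. It is the Brauer tree algebra of a line with $e-1$ edges and no exceptional vertex~\cite{Geck,Uno}. As $e\geq3$, each indecomposable projective module in this block has Loewy length three, and its head occurs just once more as a composition factor, namely as its socle. So $\rad^3\h_e=0$, and $\rad^2\h_e$ is the socle of the non-simple block.

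Let $\tau=(T_1T_2\cdots T_{e-1})^e$ be the full twist, which is central in $\Br_e$. Let $\eta\in\h_e$ be the logarithm of the unipotent part of the image of $\tau$. Then $\eta$ is central and nilpotent.

\begin{lemma}\label{He}
The following hold in $\h_e$.
\begin{enumerate}
\item $\eta\in\rad^2\h_e$. Hence $\eta^2=0$, and $\eta$ kills every non-projective indecomposable module.
\item $m_{(e)}\in\eta\h_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\eta$ acts on each indecomposable projective module as a nilpotent endomorphism. So it kills the simple blocks and maps the non-simple block into its socle. Over a self-injective algebra the socle kills every non-projective indecomposable module, which proves (1).

For (2), write $m=m_{(e)}$ and $m'=m_{(e-1,1)}$. We have $\tau=K\tau'$, where $\tau'$ is the full twist on the first $e-1$ strands and
\[K=T_{e-1}\cdots T_1T_1\cdots T_{e-1}=q^{e-1}\Big(1+(q-1)\sum_{i=1}^{e-1}q^{i-e}T_{(i,e)}\Big).\]
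Now $\tau'm'=q^{(e-1)(e-2)}m'$ and $T_{(i,e)}m'=q^{e-1-i}T_iT_{i+1}\cdots T_{e-1}m'$, while $m=m'+\sum_{i}T_iT_{i+1}\cdots T_{e-1}m'$. Therefore
\[\tau m'=q^{e(e-2)}\big(m'+(q-1)m\big)=m'+(q-1)m.\]
Also $\tau m=q^{e(e-1)}m=m$. It follows that $\eta m'=(q-1)m$.
\end{proof}

Say that an $\h_e$-module is \emph{almost semisimple} if it is the direct sum of a semisimple module and a projective module.

\begin{lemma}\label{Exact}
Let $0\to U\to V\to W\to0$ be an exact sequence of $\h_e$-modules in which $U$ and $W$ are almost semisimple. Then $0\to m_{(e)}U\to m_{(e)}V\to m_{(e)}W\to0$ is exact.
\end{lemma}

\begin{proof}
Projective modules are injective, so the projective summands of $U$ and $W$ split off from the sequence. We may therefore assume that $U$ and $W$ are semisimple. Then all three modules are killed by $\rad^2\h_e$, which contains $m_{(e)}$ by Lemma~\ref{He}.
\end{proof}

Our source of almost semisimple modules is the following part of a conjecture of Kashiwara. It was proved by Mochizuki~\cite{Mochizuki}, building on work of Sabbah. A second proof is due to Drinfeld~\cite{Drinfeld}, whose hypothesis was established in the necessary cases in~\cite{BoKh,Gaitsgory}.

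\begin{theorem}[\cite{Drinfeld,Mochizuki}]\label{Kashiwara}
Let $t$ be a regular function on a smooth complex quasi-projective variety $Z$, and let $\F$ be a semisimple perverse sheaf on $Z$ with complex coefficients. Filter the nearby cycles $\psi_t\F$ by the monodromy filtration associated with the logarithm of the unipotent part of the monodromy. Then the graded pieces are semisimple perverse sheaves.
\end{theorem}

Let $\PB_r$ be the pure braid group, that is, the fundamental group of the space $\Conf_r$ of ordered $r$-tuples of distinct complex numbers. Suppose $k\geq0$ and $k+e\leq r$, and put $r'=r-e+1$. There is a \emph{cabling homomorphism}
\[\PB_e\times\PB_{r'}\longrightarrow\PB_r.\]
On the first factor it is the inclusion of the pure braids on the strands $k+1,\ldots,k+e$. On the second it replaces strand $k+1$ by $e$ parallel strands.

\begin{lemma}\label{Braid}
Let $V$ be a semisimple complex representation of $\PB_r$. Let $\zeta\in\End_\C(V)$ be the logarithm of the unipotent part of $\tau\in\PB_e$, and suppose that $\zeta^2=0$. Then $\im\zeta$ and $\ker\zeta/\im\zeta$ are semisimple as representations of each of the groups $\PB_e$ and $\PB_{r'}$.
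\end{lemma}

\begin{proof}
Let $U=\{u\in\Conf_e\mid u_1=0,\ u_2=1\}$ and $Z_0=U\times\Conf_{r'}$. Let $Z$ be the Zariski open subset of $\C\times Z_0$ consisting of the points $(t,u,y)$ such that $y_{k+1}+tu_i\neq y_j$ for all $i$ and all $j\neq k+1$. The zero fibre of $t$ is $Z_0$, and
\[(t,u,y)\longmapsto(y_1,\ldots,y_k,\ y_{k+1}+tu_1,\ldots,y_{k+1}+tu_e,\ y_{k+2},\ldots,y_{r'})\]
is an isomorphism from $Z\setminus Z_0$ to $\Conf_r$. A punctured tubular neighbourhood of $Z_0$ is homotopy equivalent to $\C^\times\times U\times\Conf_{r'}$. Since $\C^\times\times U$ is the quotient of $\Conf_e$ by translations, the fundamental group of this neighbourhood is $\PB_e\times\PB_{r'}$. It maps to $\PB_r$ by the cabling homomorphism, and the loop around $t=0$ is $\tau$.

Regard $V$ as a local system on $Z\setminus Z_0$ and let $\F$ be its intermediate extension to $Z$, which is a semisimple perverse sheaf. Up to shift, $\psi_t\F$ is the local system on $Z_0$ given by the action of $\pi_1(Z_0)$ on $V$, and its monodromy automorphism is $\tau$. As $\zeta^2=0$, the monodromy filtration is $0\subseteq\im\zeta\subseteq\ker\zeta\subseteq V$. By Theorem~\ref{Kashiwara}, $\pi_1(Z_0)$ acts semisimply on each graded piece. So does the central element $\tau$, because $\zeta$ acts there as zero. Hence the pieces are semisimple for $\PB_e\times\PB_{r'}$, and so for each factor by Clifford's theorem.
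\end{proof}

For $0\leq k\leq n/e$, let $\alpha(k)=(e^k,1^{n-ke})$, extended by zeros to have $n$ parts, and write $m_k=m_{\alpha(k)}$. If $(k+1)e\leq n$, let $\h^{[k]}\cong\h_e$ be the subalgebra of $\h$ generated by $T_{ke+1},\ldots,T_{ke+e-1}$. It commutes with $m_k$, and $m_{k+1}$ is the product of $m_k$ and the element $m_{(e)}$ of $\h^{[k]}$.

\begin{proposition}\label{AlmostSS}
Let $D$ be a simple $\h$-module and suppose that $(k+1)e\leq n$. Then $m_kD$ is an almost semisimple $\h^{[k]}$-module.
\end{proposition}

\begin{proof}
Let $r_k=n-k(e-1)$. Map $\PB_{r_k}$ to $\PB_n$ by replacing each of the first $k$ strands by $e$ parallel strands. The image commutes with the braids inside these $k$ cables, so $\PB_{r_k}$ acts on $m_kD$. We prove by induction on $k$ that this action is semisimple, and obtain the proposition along the way. For $k=0$ we use Clifford's theorem, since $D$ is a simple representation of $\Br_n$.

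Suppose that $V=m_kD$ is semisimple for $\PB_{r_k}$ and that $(k+1)e\leq n$. Consider the cabling homomorphism $\PB_e\times\PB_{r_{k+1}}\to\PB_{r_k}$. The first factor acts on $V$ through $\h^{[k]}$, so the operator $\zeta$ of Lemma~\ref{Braid} is the action of $\eta\in\h^{[k]}$, which has square zero. By that lemma, $\ker\zeta/\im\zeta$ is semisimple for $\PB_e$. This subgroup has finite index in $\Br_e$, so $\ker\zeta/\im\zeta$ is a semisimple $\h^{[k]}$-module. By Lemma~\ref{He}(1), each non-projective indecomposable summand of the $\h^{[k]}$-module $V$ is also a summand of $\ker\zeta/\im\zeta$, and is therefore simple. Thus $V$ is almost semisimple.

Finally, Lemma~\ref{He}(2) shows that $m_{k+1}D\subseteq\im\zeta$. By Lemma~\ref{Braid} again, $m_{k+1}D$ is semisimple for $\PB_{r_{k+1}}$. This completes the induction.
\end{proof}

\begin{corollary}\label{StaysExact}
Let $0\to D^\mu\to X\to D^\la\to0$ be an exact sequence of $\h$-modules. Then $0\to m_kD^\mu\to m_kX\to m_kD^\la\to0$ is exact for $0\leq k\leq n/e$.
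\end{corollary}

\begin{proof}
We have $m_0=1$. If the sequence for $k$ is exact and $(k+1)e\leq n$, then by Proposition~\ref{AlmostSS} we may apply Lemma~\ref{Exact} to it, as a sequence of $\h^{[k]}$-modules. This gives the sequence for $k+1$.
\end{proof}

We now return to the $q$-Schur algebra.

\begin{lemma}\label{Detect}
If $M$ is an $\Sch$-module such that $M_{\alpha(k)}=0$ for all $0\leq k\leq n/e$, then $M=0$.
\end{lemma}

\begin{proof}
It is enough to show that each simple module $L(\nu)$ has some $\alpha(k)$ as a weight. Write $\nu=\kappa+e\sigma$, where $\kappa$ is $e$-restricted and $\sigma\vdash k$. By the quantum version of Steinberg's tensor product theorem~\cite[\S3.2]{Donkin}, the character of $L(\nu)$ is the product of the character of $L(\kappa)$ and the Schur polynomial $s_\sigma(x_1^e,\ldots,x_n^e)$. Both factors are symmetric and have non-negative coefficients. The first involves $x_{k+1}x_{k+2}\cdots x_{k+n-ke}$, because $\kappa$ is $e$-restricted, and the second involves $x_1^e\cdots x_k^e$.
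\end{proof}

\begin{proof}[Proof of Theorem~\ref{ExtThm}]
For an $\h$-module $X$, put $X^\natural=\bigoplus_\alpha m_\alpha X$. Since $\h$ is self-injective, every homomorphism $\varphi:m_\alpha\h\to m_\beta\h$ is left multiplication by an element of $\h$. So the rule $m_\alpha x\mapsto\varphi(m_\alpha)x$ gives a well-defined map $m_\alpha X\to m_\beta X$. These maps make $X^\natural$ into an $\Sch$-module, functorially in $X$, whose image under the Schur functor is $X$. The functor $\natural$ preserves injections and surjections.

The surjections $\h\to m_\alpha\h$ show that $X^\natural$ is generated by its $\omega$-weight space. The inclusions $m_\alpha\h\to\h$ show that every non-zero submodule meets this weight space. Hence $X^\natural$ is simple if $X$ is, and so $(D^\la)^\natural\cong L(\la)$.

An extension $0\to D^\mu\to X\to D^\la\to0$ therefore gives a complex
\[0\longrightarrow L(\mu)\longrightarrow X^\natural\longrightarrow L(\la)\longrightarrow0\]
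which is exact except possibly in the middle. By Corollary~\ref{StaysExact}, the $\alpha(k)$-weight spaces of its homology are all zero. By Lemma~\ref{Detect} the complex is exact, and the Schur functor takes it to the given extension. This proves surjectivity.

For injectivity, let $M$ be an extension of $L(\la)$ by $L(\mu)$ and suppose that $D^\mu$ has a complement $C$ in $M_\omega$. The submodule $\Sch C$ of $M$ has $\omega$-weight space $C$. It is therefore non-zero and does not contain the submodule $L(\mu)$, so the extension splits.
\end{proof}

\subsection{Proof of Theorem~\ref{SymThm}}\label{SymProof}

The idea that Loewy lengths detect the Kazhdan--Lusztig character formula is due to Irving~\cite{Irving}, who worked in category $\mathcal{O}$. It rests on Vogan's reformulation of that formula in terms of wall-crossing functors~\cite{Vogan}; see also Andersen~\cite{Andersen}. We give a direct version of the argument for parity sheaves, and transfer it to the symmetric group.

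The Loewy length of a block of $F\sym_n$ depends only on the characteristic of $F$, so we may take $F$ to be a sufficiently large finite field. Let $Y$ be the flag variety of $\mathrm{GL}_N(\C)$, which has dimension $w$, and let $Y_x$, for $x\in\sym_N$, be its Bruhat cells. Let $\E_x$ be the indecomposable parity complex~\cite{JMW} with coefficients in $F$ which is supported on the closure of $Y_x$ and restricts to $F_{Y_x}[\ell(x)]$ on $Y_x$. It is Verdier self-dual. Consider the finite-dimensional algebra
\[\Alg=\bigoplus_{x,y\in\sym_N}\Hom^\bullet(\E_x,\E_y).\]

\begin{proposition}\label{Transfer}
Let $B$ be the principal block of $F\sym_{pw}$, where $p>N$. There exist an idempotent $b\in B$ and a surjective algebra homomorphism $bBb\to\Alg$. Furthermore $\Hom^\bullet(\E_x,\E_y)\subseteq\rad\Alg$ if $x\neq y$.
\end{proposition}

\begin{proof}
Let $G=\mathrm{SL}_N$ over $F$, let $\rho=(N-1,\ldots,1,0)$ and let $\Omega=\{(p-1)\rho+x\rho\mid x\in\sym_N\}$. Soergel's modular category $\mathcal{O}$~\cite{Soergel} is obtained from the category of $G$-modules whose composition factors have highest weights strongly linked to $p\rho$, by factoring out the Serre subcategory generated by the simple modules with highest weight outside $\Omega$.

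We use two theorems of Achar and Riche~\cite[\S2]{AR}. First, for $p>N$ the highest weight category $\mathcal{O}$ is equivalent to the category of Bruhat-constructible perverse sheaves on $Y$. Secondly, the tilting objects in the latter category form a category equivalent to that of parity complexes on $Y$ with morphism spaces $\Hom^\bullet$, and the indecomposable tilting objects correspond bijectively to the $\E_x$. So $\Alg$ is the endomorphism algebra of the sum of the indecomposable tilting objects of $\mathcal{O}$. This implies the last statement of the proposition.

The quotient functor is full on tilting modules, and takes the indecomposable tilting $G$-modules $T(\la)$, for $\la\in\Omega$, to the indecomposable tilting objects of $\mathcal{O}$~\cite[Appendix]{Donkin}. Thus $\Alg$ is a quotient of $\End_G(T)$, where $T=\bigoplus_{\la\in\Omega}T(\la)$.

Each $\la\in\Omega$ is a partition of $pw$ with fewer than $p$ parts, and so is $p$-regular. Its beta-numbers $\la+\rho=p\rho+x\rho$ are congruent modulo $p$ to $0,1,\ldots,N-1$ in some order, so its $p$-core is empty. Let $V$ be the natural $G$-module. The map $F\sym_{pw}\to\End_G(V^{\otimes pw})$ is surjective~\cite{DCP}. For $p$-regular $\la$ the module $T(\la)$ is a summand of $V^{\otimes pw}$, and the corresponding simple $F\sym_{pw}$-module lies in the block of $\la$~\cite{Erdmann}. So a projection of $V^{\otimes pw}$ onto $T$ lifts to an idempotent $b\in B$, and $bBb$ maps onto $\End_G(T)$.
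\end{proof}

It remains to show that $\rad^{2w+2}\Alg\neq0$. For a parity complex $\F$, let $\F(x)$ be the graded vector space whose component $\F(x)^j$ is the cohomology in degree $j-\ell(x)$ of the stalk of $\F$ at a point of $Y_x$. Then $\E_x(x)$ is one-dimensional and lies in degree $0$. By the defining property of the Kazhdan--Lusztig basis, the hypothesis of Theorem~\ref{SymThm} says that
\begin{equation}\label{Bad}
\E_y(x)^m\neq0\quad\text{for some }x\neq y\text{ and some }m\geq0.
\end{equation}

For a simple reflection $s$, let $\pi_s$ be the corresponding $\mathbb{P}^1$-fibration of $Y$ and let $\theta_s=\pi_s^\ast\pi_{s\ast}[1]$. This functor preserves parity complexes, and has a counit $\epsilon:\theta_s\F\to\F[1]$. We need three standard facts about a parity complex $\F$; see~\cite[\S\S2.1, 4.1]{JMW}.

\begin{itemize}
\item[(a)] The restriction map $\Hom^\bullet(\F,\E_x)\to\Hom^\bullet(\F|_{Y_x},\E_x|_{Y_x})$ is surjective.
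\item[(b)] Suppose $x<xs$. The cohomology sheaves of $\theta_s\F$ are constant on the fibres of $\pi_s$, so $\mathcal{G}(x)^{j-1}\cong\mathcal{G}(xs)^j$ for every summand $\mathcal{G}$ of $\theta_s\F$. Dividing a fibre into an affine line and a point gives exact sequences, natural in $\F$,
\[0\longrightarrow\F(xs)^{j-1}\longrightarrow(\theta_s\F)(xs)^j\longrightarrow\F(x)^j\longrightarrow0.\]
\item[(c)] Suppose $x<xs$. Then $\theta_s\E_x=\E_{xs}\oplus\mathcal{G}$, where $\mathcal{G}(xs)=0$. By (b) we also have $\mathcal{G}(x)=0$, so $\mathcal{G}$ is a sum of shifts of complexes $\E_u$ with $u\neq x,xs$.
\end{itemize}
For $x<xs$, fix a decomposition as in (c) and let $\delta_{x,s}:\E_{xs}\to\E_x[1]$ be the restriction of $\epsilon$.

\begin{lemma}\label{Lowest}
The space $H^j(Y,\E_x)$ is zero for $j<-\ell(x)$ and is one-dimensional for $j=-\ell(x)$. Each map $\delta_{x,s}$ induces an isomorphism between these one-dimensional spaces.
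\end{lemma}

\begin{proof}
The first statement is clear for $x=1$. Suppose that it holds for $x$ and that $x<xs$. We have $H^j(Y,\theta_s\E_x)\cong H^{j+1}(Y,\E_x)\oplus H^{j-1}(Y,\E_x)$, and $\epsilon$ maps this space onto $H^{j+1}(Y,\E_x)$. So the lowest cohomology of $\theta_s\E_x$ is one-dimensional, lies in degree $-\ell(xs)$ and is mapped isomorphically by $\epsilon$. It comes from the summand $\E_{xs}$, because (a), applied to the constant sheaf, shows that $H^{-\ell(xs)}(Y,\E_{xs})\neq0$.
\end{proof}

\begin{lemma}\label{RadSquare}
If Equation~\ref{Bad} holds then $\delta_{x,s}\in\rad^2\Alg$ for some $x$ and $s$ with $x<xs$.
\end{lemma}

\begin{proof}
Choose $x$, $y$ and $m$ as in Equation~\ref{Bad} with $\ell(x)$ maximal. Thus
\begin{equation}\label{Max}
\E_z(u)^j=0\quad\text{whenever }\ell(u)>\ell(x),\ z\neq u\text{ and }j\geq0.
\end{equation}
Since $x<y$, there is a simple reflection $s$ with $x<xs$. We must have $y<ys$. For otherwise $\E_y$ is a summand of $\theta_s\E_{ys}$, and (b) gives $\E_y(xs)^{m+1}\neq0$. This is impossible if $y=xs$, and contradicts Equation~\ref{Max} if $y\neq xs$.

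By (a), there is a map $\varphi:\E_y\to\E_x[-m]$ which is non-zero on the stalk at $x$. Let $\mathrm{pr}:\theta_s\E_x\to\E_{xs}$ be the projection. By the naturality in (b), the map
\[\mathrm{pr}\circ\theta_s\varphi:\theta_s\E_y\longrightarrow\E_{xs}[-m]\]
is non-zero on the stalk at $xs$. The same is then true of its restriction to some indecomposable summand $\E_z[-j]$ of $\theta_s\E_y$. In particular $\E_z(xs)^{m-j}\neq0$.

We claim that $z=xs$. If not, then $z>xs$, and $j>m\geq0$ by Equation~\ref{Max}. So $(\theta_s\E_y)(z)$ is non-zero in the positive degree $j$. Write $\{z,zs\}=\{u,us\}$ with $u<us$. Both elements are longer than $x$, and $us\neq y$ because $y<ys$. By Equation~\ref{Max}, $\E_y(u)$ lies in degrees at most $0$ and $\E_y(us)$ lies in negative degrees. By (b), both $(\theta_s\E_y)(us)$ and $(\theta_s\E_y)(u)$ then lie in degrees at most $0$. This contradiction proves the claim.

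Hence $z=xs$ and $j=m$. An endomorphism of the indecomposable object $\E_{xs}$ which is non-zero on the stalk at $xs$ is not nilpotent, and so is invertible. Omitting shifts from the notation, we obtain a map $\sigma:\E_{xs}\to\theta_s\E_y$ such that $\mathrm{pr}\circ\theta_s\varphi\circ\sigma$ is the identity. By the naturality of the counit,
\[\epsilon\circ\theta_s\varphi\circ\sigma=\varphi\circ\epsilon\circ\sigma\]
as maps from $\E_{xs}$ to $\E_x$. By (c), the left-hand side is the sum of $\delta_{x,s}$ and of maps which factor through complexes $\E_u$ with $u\neq x,xs$. The right-hand side factors through $\E_y$, and $y\neq x,xs$. The result follows from the last statement of Proposition~\ref{Transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{SymThm}]
Take $x$ and $s$ as in Lemma~\ref{RadSquare}. Choose a reduced expression $s_1s_2\cdots s_w$ for the longest element of $\sym_N$ which has $x$ and $xs$ among its initial subproducts $x_i=s_1\cdots s_i$. Put
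\[\gamma=\delta_{x_0,s_1}\circ\delta_{x_1,s_2}\circ\cdots\circ\delta_{x_{w-1},s_w}.\]
Each of the $w$ factors lies in $\rad\Alg$ and one of them lies in $\rad^2\Alg$, so $\gamma\in\rad^{w+1}\Alg$. Verdier duality is an anti-automorphism of $\Alg$, so the dual map $\gamma^\vee$ also lies in $\rad^{w+1}\Alg$.

Up to shift, $\gamma$ is a map from the constant sheaf on $Y$ to the skyscraper sheaf at the point $Y_1$. By Lemma~\ref{Lowest} it is non-zero, so it is a non-zero multiple of the restriction map. Hence $\gamma^\vee\circ\gamma$ is a non-zero multiple of the class of a point in $H^{2w}(Y,F)$, and $\rad^{2w+2}\Alg\neq0$. By Proposition~\ref{Transfer} we have $\rad^{2w+2}(bBb)\neq0$, and therefore $\rad^{2w+2}B\neq0$.
\end{proof}

\section{Dipper--James Specht modules}\label{DJ}

We finish by translating Theorem~\ref{Loewy} for readers who use the other common convention. Let $\h$ again be defined in characteristic zero, with $e\geq3$. The Specht module of Dipper and James is $S(\la)=(S^\la)^\diamond$; see~\cite[\S4]{Lyle}. By Equation~\ref{dual} it is isomorphic to $(S^{\la'})^\#$, and if $\la$ is $e$-regular then its head is $D(\la)=(D^{\la'})^\#$. Twisting by an automorphism preserves Loewy series, so Theorem~\ref{Loewy} takes the following form.

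\begin{theorem}
Suppose that $\la$ and $\mu$ are $e$-regular partitions of $n$. Then
\[\sum_{j\geq0}[\rad^jS(\la)/\rad^{j+1}S(\la):D(\mu)]\,v^j\]
is the coefficient of $\la$ in the canonical basis vector $G(\mu)$. If $\la$ does not strictly dominate $\mu$, then the coefficient of $v$ in this polynomial is $\dim\Ext^1_\h(D(\la),D(\mu))$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{AR} P.~N. Achar and S.~Riche, \emph{Modular perverse sheaves on flag varieties I: tilting and parity sheaves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem{Andersen} H.~H. Andersen, \emph{An inversion formula for the Kazhdan--Lusztig polynomials for affine Weyl groups}, Adv. Math. \textbf{60} (1986).

\bibitem{Ariki} S.~Ariki, \emph{On the decomposition numbers of the Hecke algebra of $G(m,1,n)$}, J. Math. Kyoto Univ. \textbf{36} (1996).

\bibitem{BGS} A.~Beilinson, V.~Ginzburg and W.~Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. \textbf{9} (1996).

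\bibitem{BoKh} G.~B\"ockle and C.~Khare, \emph{Mod $\ell$ representations of arithmetic fundamental groups II: a conjecture of A.~J. de Jong}, Compos. Math. \textbf{142} (2006).

\bibitem{arc} C.~Bowman, A.~Dell'Arciprete, M.~De Visscher, A.~Hazi, R.~Muth and C.~Stroppel, \emph{Quiver presentations and Schur--Weyl duality for Khovanov arc algebras}, preprint, 2024.

\bibitem{BK} J.~Brundan and A.~Kleshchev, \emph{Graded decomposition numbers for cyclotomic Hecke algebras}, Adv. Math. \textbf{222} (2009).

\bibitem{CT} J.~Chuang and K.~M. Tan, \emph{Filtrations in Rouquier blocks of symmetric groups and Schur algebras}, Proc. London Math. Soc. \textbf{86} (2003).

\bibitem{DCP} C.~de Concini and C.~Procesi, \emph{A characteristic free approach to invariant theory}, Adv. Math. \textbf{21} (1976).

\bibitem{Donkin} S.~Donkin, \emph{The $q$-Schur algebra}, London Math. Soc. Lecture Note Ser. \textbf{253}, Cambridge University Press, 1998.

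\bibitem{DEN} S.~R. Doty, K.~Erdmann and D.~K. Nakano, \emph{Extensions of modules over Schur algebras, symmetric groups and Hecke algebras}, Algebr. Represent. Theory \textbf{7} (2004).

\bibitem{Drinfeld} V.~Drinfeld, \emph{On a conjecture of Kashiwara}, Math. Res. Lett. \textbf{8} (2001).

\bibitem{Erdmann} K.~Erdmann, \emph{Symmetric groups and quasi-hereditary algebras}, in Finite-dimensional algebras and related topics (Ottawa, 1992), Kluwer, 1994.

\bibitem{FL} M.~Fayers and S.~Lyle, \emph{The reducible Specht modules for the Hecke algebra $\h_{\C,-1}(\sym_n)$}, J. Algebraic Combin. \textbf{37} (2013); arXiv:1106.5602.

\bibitem{FT} M.~Fayers and K.~M. Tan, \emph{The ordinary quiver of a weight three block of the symmetric group is bipartite}, Adv. Math. \textbf{209} (2007).

\bibitem{Gaitsgory} D.~Gaitsgory, \emph{On de Jong's conjecture}, Israel J. Math. \textbf{157} (2007).

\bibitem{Geck} M.~Geck, \emph{Brauer trees of Hecke algebras}, Comm. Algebra \textbf{20} (1992).

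\bibitem{Irving} R.~S. Irving, \emph{Projective modules in the category $\mathcal{O}_S$: Loewy series}, Trans. Amer. Math. Soc. \textbf{291} (1985).

\bibitem{JMW} D.~Juteau, C.~Mautner and G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem{KN} A.~S. Kleshchev and D.~K. Nakano, \emph{On comparing the cohomology of general linear and symmetric groups}, Pacific J. Math. \textbf{201} (2001).

\bibitem{KS} A.~S. Kleshchev and J.~Sheth, \emph{On extensions of simple modules over symmetric and algebraic groups}, J. Algebra \textbf{221} (1999).

\bibitem{LLT} A.~Lascoux, B.~Leclerc and J.-Y. Thibon, \emph{Hecke algebras at roots of unity and crystal bases of quantum affine algebras}, Comm. Math. Phys. \textbf{181} (1996).

\bibitem{LT} B.~Leclerc and J.-Y. Thibon, \emph{Canonical bases of $q$-deformed Fock spaces}, Internat. Math. Res. Notices (1996).

\bibitem{Lyle} S.~Lyle, \emph{On homomorphisms indexed by semistandard tableaux}, Algebr. Represent. Theory \textbf{16} (2013).

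\bibitem{Maksimau} R.~Maksimau, \emph{Quiver Schur algebras and Koszul duality}, J. Algebra \textbf{406} (2014).

\bibitem{Mathas} A.~Mathas, \emph{Iwahori--Hecke algebras and Schur algebras of the symmetric group}, Univ. Lecture Ser. \textbf{15}, Amer. Math. Soc., 1999.

\bibitem{Mochizuki} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules I, II}, Mem. Amer. Math. Soc. \textbf{185} (2007).

\bibitem{Murphy} G.~E. Murphy, \emph{The representations of Hecke algebras of type $A_n$}, J. Algebra \textbf{173} (1995).

\bibitem{Scopes} J.~Scopes, \emph{Symmetric group blocks of defect two}, Quart. J. Math. Oxford \textbf{46} (1995).

\bibitem{Shan} P.~Shan, \emph{Graded decomposition matrices of $v$-Schur algebras via Jantzen filtration}, Represent. Theory \textbf{16} (2012).

\bibitem{SVV} P.~Shan, M.~Varagnolo and E.~Vasserot, \emph{Koszul duality of affine Kac--Moody algebras and cyclotomic rational double affine Hecke algebras}, Adv. Math. \textbf{262} (2014).

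\bibitem{Soergel} W.~Soergel, \emph{On the relation between intersection cohomology and representation theory in positive characteristic}, J. Pure Appl. Algebra \textbf{152} (2000).

\bibitem{TanParity} K.~M. Tan, \emph{Parities of $v$-decomposition numbers and an application to symmetric group algebras}, preprint, 2006.

\bibitem{Tan} K.~M. Tan, \emph{Martin's conjecture holds for weight $3$ blocks of symmetric groups}, J. Algebra \textbf{320} (2008).

\bibitem{Uno} K.~Uno, \emph{On representations of non-semisimple specialized Hecke algebras}, J. Algebra \textbf{149} (1992).

\bibitem{Vogan} D.~A. Vogan, \emph{Irreducible characters of semisimple Lie groups II: the Kazhdan--Lusztig conjectures}, Duke Math. J. \textbf{46} (1979).

\bibitem{Webster} B.~Webster, \emph{Rouquier's conjecture and diagrammatic algebra}, Forum Math. Sigma \textbf{5} (2017).

\bibitem{Williamson} G.~Williamson, \emph{Schubert calculus and torsion explosion}, with an appendix by A.~Kontorovich, P.~J. McNamara and G.~Williamson, J. Amer. Math. Soc. \textbf{30} (2017).

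\end{thebibliography}
\end{document}
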